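\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=red,linkcolor=black]{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ttt}{{\mathsf{Top}}}
\newcommand{\tree}{{\mathsf{Tree}}}
\newcommand{\low}{{\mathsf{Low}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mlemma}[theorem]{Main Lemma}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[$p$-harmonic measure and quantitative connectivity]{$p$-harmonic measure and quantitative connectivity: a geometric characterization of the weak-$A_\infty$ condition}
\author{Claude}
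\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $1<p<\infty$, we characterize the open sets $\Omega\subset\R^{n+1}$ with $n$-AD-regular boundary whose $p$-harmonic measures satisfy the weak-$A_\infty$ condition. Under the corkscrew condition, this happens if and only if $\partial\Omega$ is uniformly $n$-rectifiable and the weak local John condition holds. In general, it happens if and only if every point of $\Omega$ is joined by carrot curves to a big piece of $\partial\Omega$ lying in a uniformly $n$-rectifiable set. In particular, the condition does not depend on $p$. This extends to the $p$-Laplacian the theorem of Azzam, Hofmann, Martell, Mourgoglou and Tolsa on harmonic measure. The characterization without corkscrews is new also for $p=2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A positive $p$-harmonic function that vanishes on part of the boundary of an open set defines a measure there, its $p$-harmonic measure. For $p=2$ and the Green function, this is harmonic measure. In this paper we determine, among the open sets with Ahlfors--David regular boundary, those for which these measures are absolutely continuous with respect to surface measure in a scale invariant way.

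We begin with some definitions. A closed set $E\subset\R^{n+1}$ is {\it $n$-AD-regular} if
$$C_0^{-1}r^n\leq\HH^n(E\cap B(x,r))\leq C_0r^n\quad\text{for $x\in E$ and $0<r<\diam E$.}$$
It is {\it uniformly $n$-rectifiable} if, in addition, a fixed proportion of each such set $E\cap B(x,r)$ lies in the image of an $n$-dimensional ball of radius $r$ under a map with uniformly bounded Lipschitz constant \cite{DS}. Throughout the paper $n\geq2$, and $\Omega\subset\R^{n+1}$ is an open set whose boundary is $n$-AD-regular. We write
$$E=\partial\Omega,\qquad \sigma=\HH^n|_E,\qquad \delta(y)=\dist(y,E).$$
The {\it corkscrew condition} asks that $\Omega\cap B(x,r)$ contain a ball of radius $cr$ whenever $x\in E$ and $0<r<\diam E$.

Let $1<p<\infty$ and let $B$ be a ball centered on $E$. We denote by $\PP(B)$ the class of continuous functions $u\geq0$ on $B$ which vanish on $B\setminus\Omega$ and solve $\dv(|\nabla u|^{p-2}\nabla u)=0$ in $B\cap\Omega$. Such a function is a weak subsolution in $B$. Its {\it $p$-harmonic measure} is the positive measure $\mu_u$ on $E\cap B$ given by
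$$\int\varphi\,d\mu_u=-\int|\nabla u|^{p-2}\nabla u\cdot\nabla\varphi\,dy,\qquad\varphi\in C_c^\infty(B).$$
We say that $p$-harmonic measure satisfies the {\it weak-$A_\infty$ condition} if for each $\ve>0$ there is $\ve'>0$ with the following property. For every ball $B$ centered on $E$ with $r(B)<\diam E$, every $u\in\PP(4B)$ and every Borel set $A\subset E\cap B$,
\begin{equation}\label{eqainfty}
\sigma(A)\leq\ve'\sigma(B)\quad\Longrightarrow\quad\mu_u(A)\leq\ve\,\mu_u(2B).
\end{equation}
The usual weak-$A_\infty$ condition for harmonic measure is the same requirement with $p=2$, imposed only on Green functions with pole outside $4B$.

For harmonic measure, quantitative absolute continuity was proved by Dahlberg \cite{Da} in Lipschitz domains, and by David and Jerison \cite{DJ} and Semmes \cite{Se} in chord-arc domains. Bennewitz and Lewis \cite{BL} obtained the weak-$A_\infty$ condition in situations where harmonic measure need not be doubling. An example of Bishop and Jones \cite{BJ} shows that uniform rectifiability alone is not enough, and that some connectivity is needed.

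The right notion of connectivity was found by Hofmann and Martell \cite{HM}. A {\it $\lambda$-carrot curve} from $X\in\Omega$ to $x\in E$ is a rectifiable curve $\gamma$ with these endpoints which satisfies $\delta(\gamma(t))\geq\lambda t$ when parametrized by arc length starting at $x$. The set $\Omega$ satisfies the {\it weak local John condition} if there are $\lambda,\theta\in(0,1)$ such that, for every $X\in\Omega$ with $\delta(X)<\diam E$, there is a compact set $F_X\subset E$ with
\begin{equation}\label{eqjohn}
\sigma(F_X)\geq\theta\,\delta(X)^n,\quad\text{and there is a $\lambda$-carrot curve from $X$ to each $x\in F_X$.}
\end{equation}
Under the corkscrew condition, harmonic measure is in weak-$A_\infty$ exactly when $E$ is uniformly $n$-rectifiable and the weak local John condition holds. Sufficiency was proved in \cite{HM}, the necessity of uniform rectifiability in \cite{HLMN}, and the necessity of the John condition by Azzam, Mourgoglou and Tolsa \cite{AMT}. The complete result is in \cite{AHMMT}, and it also characterizes the solvability of the Dirichlet problem for the Laplacian in some $L^q$. Recently Capdevila Jov\'e \cite{Ca} showed that the John condition in this theorem can be replaced by a formally weaker one. See \cite{To} for a survey. Without corkscrews the theorem is false, since the weak-$A_\infty$ condition no longer forces $E$ to be uniformly rectifiable \cite[Appendix A]{AHMMT}.

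Less is known for $p\neq2$. Lewis and Nystr\"om proved that $p$-harmonic measure is in $A_\infty$ in Lipschitz domains \cite{LN1} and in chord-arc domains \cite{LN2}. In the converse direction, Hofmann, Le, Martell and Nystr\"om \cite{HLMN}, building on work of Lewis and Vogel \cite{LV}, showed that the boundary is uniformly rectifiable if each ball carries a non-trivial $p$-harmonic measure with a suitable reverse H\"older estimate. To our knowledge, no connectivity condition was known to be necessary, and no characterization was available for any $p\neq2$.

We say that $\Omega$ satisfies the {\it rectifiable John condition} if it satisfies the weak local John condition with sets $F_X$ that are contained in uniformly $n$-rectifiable sets $\Sigma_X$, whose constants do not depend on $X$. Our main result is the following.

\begin{theorem}\label{teo1}
Let $\Omega\subset\R^{n+1}$, $n\geq2$, be open, with $n$-AD-regular boundary, and let $1<p<\infty$. The following are equivalent.
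\begin{itemize}
\item[(a)] $p$-harmonic measure satisfies the weak-$A_\infty$ condition.
\item[(b)] $\Omega$ satisfies the rectifiable John condition.
\item[(c)] There are $q>1$ and $C$ such that, for every ball $B$ centered on $E$ with $r(B)<\diam E$ and every $u\in\PP(4B)$, we have $\mu_u\ll\sigma$ on $B$ and
$$\left(\frac1{\sigma(B)}\int_B\Bigl(\frac{d\mu_u}{d\sigma}\Bigr)^qd\sigma\right)^{1/q}\leq C\,\frac{\mu_u(2B)}{\sigma(B)}.$$
\item[(d)] Harmonic measure satisfies the weak-$A_\infty$ condition.
\end{itemize}
The constants in each statement depend only on $n$, $p$, $C_0$ and the constants in any of the others.
\end{theorem}

Thus the weak-$A_\infty$ condition holds for one exponent if and only if it holds for all of them, and it is invariant under bilipschitz maps of $\R^{n+1}$. In the presence of corkscrews we obtain the exact analogue of \cite{AHMMT}.

\begin{coro}\label{coro1}
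Suppose in addition that $\Omega$ satisfies the corkscrew condition. Then $p$-harmonic measure is in weak-$A_\infty$ if and only if $\partial\Omega$ is uniformly $n$-rectifiable and the weak local John condition holds.
\end{coro}

The main point is to construct the carrot curves. For this we use the key idea of \cite{AMT}. In each tree of a corona decomposition, the complement of $E$ has two sides. One stops at the first scale where the two sides can be joined by a Harnack chain with a huge constant $\Gamma$. Below that scale both sides are available. Above it, any passage between them lies where the solution is tiny. The packing constant of the stopping regions does not depend on $\Gamma$, so the total effect of these passages can be made small.

In \cite{AMT} this is carried out with the Alt--Caffarelli--Friedman formula and with Green's identity for two Green functions. Neither is available for $p\neq2$. We use instead Smirnov's theorem \cite{Sm} to decompose the field $-|\nabla u|^{p-2}\nabla u$ into curves along which $u$ decreases. An energy estimate shows that few of these curves change sides above the stopping scale. The remaining curves need not be carrot curves, but each of them tells us which side a carrot curve should follow.

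Without corkscrews we first have to produce a uniformly rectifiable set from a single solution. This is done in Section \ref{secrect} by localizing the method of \cite{LV,HLMN}. For the implication (b)$\Rightarrow$(c) we carry a lower bound for $u$ through boundedly many trees, using the theorem of Lewis and Nystr\"om in each. We conclude with a nonlinear version of the self-improvement theorem of \cite{BL}, proved by the argument of Gehring \cite{Ge}.

\section{Preliminaries}

The notation $a\lesssim b$ means $a\leq Cb$, where $C$ depends only on $n$, $p$, $C_0$ and the constants in the hypotheses at hand. Further dependence is shown by subscripts or stated explicitly. We write $a\approx b$ if $a\lesssim b\lesssim a$, and $p'=p/(p-1)$.

\subsection{Dyadic cubes and uniform $n$-rectifiability}

Let $\DD(\Sigma)$ be the David--Semmes lattice of an $n$-AD-regular set $\Sigma$ \cite{DS}. Its generations are nested partitions of $\Sigma$. A cube $Q$ of generation $j$ has side length $\ell(Q)=2^{-j}$ and a center $z_Q\in Q$, and it satisfies $\diam Q\leq\ell(Q)$ and $\HH^n(Q)\approx\ell(Q)^n$. A family $\mathcal F$ of cubes is a {\it Carleson family} if $\sum_{Q\in\mathcal F,\,Q\subset R}\ell(Q)^n\leq C\ell(R)^n$ for every cube $R$.

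We need two known results, both of which are quantitative. The first is the weak half-space approximation criterion of \cite{HLMN}.

\begin{theorem}\label{teowhsa}
Let $\Sigma$ be $n$-AD-regular. Call $Q\in\DD(\Sigma)$ $\ve$-good if there is a half-space $H$ with $\dist(Q,\partial H)\leq 10\,\ell(Q)$ such that, within $B(z_Q,\ve^{-2}\ell(Q))$, the set $H$ does not meet $\Sigma$ and each point of $\partial H$ is at distance at most $\ve\ell(Q)$ from $\Sigma$. Suppose that, for every small $\ve>0$, the cubes which are not $\ve$-good form a Carleson family. Then $\Sigma$ is uniformly $n$-rectifiable.
\end{theorem}

The second is the corona decomposition of David and Semmes \cite{DS}. The form below is contained in \cite[Lemma 2.2]{HMM}.

\begin{theorem}\label{teocorona}
Let $\Sigma$ be uniformly $n$-rectifiable and let $\eta'>0$. After removing a Carleson family, $\DD(\Sigma)$ can be partitioned into families $\mathcal S$ with the following properties. Each $\mathcal S$ has a largest cube, and contains the parents of all its other cubes. The largest cubes form a Carleson family. For each $\mathcal S$ there is a rotated graph $\Lambda$ of an $\eta'$-Lipschitz function such that $\dist(y,\Lambda)\leq\eta'\ell(Q)$ for all $Q\in\mathcal S$ and $y\in\Sigma\cap B(z_Q,2000\,\ell(Q))$.
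\end{theorem}

\subsection{$p$-harmonic measure}

We use freely the comparison principle, the inequalities of Harnack and Caccioppoli \cite{HKM}, and interior regularity. Thus a function $u\geq0$ which is $p$-harmonic in $B(y,r)$ satisfies interior $C^{1,\beta}$ estimates, obeys $|\nabla u(y)|\lesssim u(y)/r$, and is smooth where $\nabla u\neq0$. The next estimates hold because an $n$-AD-regular set is uniformly $p$-fat. See \cite[Section 3]{HLMN}, and also \cite{KZ} for the second inequality in \eqref{eqmeas}.

\begin{lemma}
There is $\alpha>0$ such that the following holds for each ball $B$ centered on $E$ with radius $r<\diam E$. If $u\geq0$ is a continuous weak subsolution in $2B$ which vanishes on $E\cap2B$, then
\begin{equation}\label{eqholder}
u(y)\lesssim\bigl(\delta(y)/r\bigr)^\alpha\sup_{2B}u\qquad\text{for $y\in B$.}
\end{equation}
If $u\in\PP(4B)$, then
\begin{equation}\label{eqmeas}
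\frac{\mu_u(B)}{r^n}\lesssim\Bigl(\frac1r\sup_{2B}u\Bigr)^{p-1}\quad\text{and}\quad
\Bigl(\frac1r\sup_{B}u\Bigr)^{p-1}\lesssim\frac{\mu_u(2B)}{r^n}.
\end{equation}
\end{lemma}

The following is due to Lewis and Nystr\"om \cite{LN1,LN2}. Here $e=(0,\dots,0,1)$.

\begin{theorem}\label{teoln}
Let $D$ be the region above the graph of a $1$-Lipschitz function, and let $w_0\in\partial D$. Let $v$ be positive and $p$-harmonic in $D\cap B(w_0,80)$ and vanish continuously on $\partial D\cap B(w_0,80)$. Set $\Delta=\partial D\cap B(w_0,4)$. Then
$$\mu_v(B(w,r))\approx r^n\bigl(v(w+re)/r\bigr)^{p-1}\quad\text{for $w\in\Delta$ and $0<r\leq4$,}$$
and $\mu_v\in A_\infty(\HH^n|_\Delta)$. In particular, $\HH^n(A)\lesssim(\mu_v(A)/\mu_v(\Delta))^c$ for Borel sets $A\subset\Delta$, with $c=c(n,p)>0$.
\end{theorem}

\subsection{Chains and carrots}

Two points are {\it joined at scale $s$ with constant $T$} if they lie on a curve of diameter at most $Ts$ on which $\delta\geq s/T$. We then write $y\sim_sy'$. By covering the curve with boundedly many balls of radius $s/(4T)$, we can replace it by one of length $\lesssim_Ts$ on which $\delta\geq s/(2T)$. Harnack's inequality applies along such a curve.

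Let $x\in E$, let $\ell$ be a power of $2$, and let $b<\ell$ be a power of $2$ or $0$. A {\it chain towards $x$ from scale $\ell$ to scale $b$} is a sequence of points $y_s$, indexed by the powers of $2$ in $[b,\ell]$, such that $|y_s-x|\leq Ts$ and consecutive points satisfy $y_s\sim_sy_{s/2}$ with constant $T$. Chains with matching endpoints can be concatenated without changing $T$. Summing the lengths of the pieces gives the following.

\begin{lemma}\label{lemchain}
If there is a chain towards $x$ from scale $1$ to scale $0$ which starts at $X\in\Omega$, then there is a $\lambda$-carrot curve from $X$ to $x$, with $\lambda=\lambda(n,T)$.
\end{lemma}

\subsection{Smirnov's decomposition}

For a simple oriented rectifiable curve $\gamma$, let $[\gamma]$ be its unit tangent times $\HH^1|_\gamma$. The next result is \cite[Theorem C]{Sm}.

\begin{theorem}\label{teosm}
Let $V$ be a finite $\R^{n+1}$-valued measure whose divergence is a finite measure. There is a measure $\pi$ on simple oriented rectifiable curves such that $V'=\int[\gamma]\,d\pi(\gamma)$ satisfies
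$$|V'|=\int\HH^1|_\gamma\,d\pi(\gamma),\qquad|V|=|V'|+|V-V'|,$$
and such that the initial and final points of the curves are distributed according to $(\dv V)^+$ and $(\dv V)^-$, respectively.
\end{theorem}

\subsection{The Main Lemmas}\label{subsecmain}

Let $X\in\Omega$, and rescale so that $\delta(X)=1<\diam E$. Take $x_0\in E$ with $|X-x_0|=1$, and set
$$K=\overline B(X,1/2),\qquad G=\Omega\cap B(X,10),\qquad B_0=B(x_0,1/10).$$
The {\it potential of $X$} is the continuous function $u\in W_0^{1,p}(G)$ which equals $1$ on $K$, vanishes outside $G$, and is $p$-harmonic in $G\setminus K$. It satisfies
\begin{equation}\label{eqdiv}
-\dv(|\nabla u|^{p-2}\nabla u)=\nu-\mu,
\end{equation}
where $\nu$ and $\mu$ are positive measures on $\partial K$ and $\partial G$, both of mass $\int|\nabla u|^p\lesssim1$. For $x\in E\cap B_0$ we have $u\in\PP(B(x,1/2))$, and $\mu=\mu_u$ on this ball. Comparison with the potential of $K$ in $B(X,1)$, together with \eqref{eqmeas}, gives $\mu(B_0)\approx1$.

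\begin{mlemma}\label{lemA}
Suppose that, for some $\ve_0>0$, we have $\mu(A)\leq\mu(B_0)/4$ for all Borel sets $A\subset E\cap B_0$ with $\sigma(A)\leq\ve_0$. Then there is a compact set $F_X\subset E$ which satisfies \eqref{eqjohn} and lies in a uniformly $n$-rectifiable set. All constants depend only on $n,p,C_0,\ve_0$.
\end{mlemma}

\begin{mlemma}\label{lemB}
Let $\delta(X)=1<\diam E$. Let $F_X\subset E$ be a compact set which satisfies \eqref{eqjohn} and lies in a uniformly $n$-rectifiable set $\Sigma$. Let $u\geq0$ be $p$-harmonic in $B(X,4/\lambda)\setminus E$. Then there is $F'\subset F_X$ with $\sigma(F')\geq\theta/2$ such that
$$\liminf_{r\to0}\,\frac1r\sup_{B(x,r)\setminus E}u\geq c\,u(X)\qquad\text{for all $x\in F'$.}$$
Here $c>0$ depends only on $n,p,C_0,\lambda,\theta$ and the constants of $\Sigma$.
\end{mlemma}

Let us deduce Theorem \ref{teo1}. Condition (a), applied to $B_0$, gives the hypothesis of Main Lemma \ref{lemA}, so (a) implies (b). For $p=2$ we have $\mu=\int\omega_G^y\,d\nu(y)\lesssim\omega_\Omega^X$ on $E$, by Harnack's inequality and the maximum principle. Hence (d) also gives that hypothesis, and (d) implies (b). In Section \ref{secrh} we derive (b)$\Rightarrow$(c) from Main Lemma \ref{lemB}. H\"older's inequality gives (c)$\Rightarrow$(a). Finally, (b) does not involve $p$, so it implies (a) for $p=2$, which contains (d).

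To prove Corollary \ref{coro1}, apply (b) at corkscrew points. Since $F_X\subset\overline B(X,\delta(X)/\lambda)$, the set $E$ has big pieces of uniformly $n$-rectifiable sets, and so it is uniformly $n$-rectifiable \cite{DS}. For the converse, take $\Sigma_X=E$.

\section{The set of good density}\label{secrect}

In this section $u$ is the potential of $X$, and the hypothesis of Main Lemma \ref{lemA} is in force.

\begin{lemma}\label{lemf0}
There is a compact set $F_0\subset E\cap B_0$ with $\mu(F_0)\approx1$ such that $\mu(B(x,r))\approx r^n$ for all $x\in F_0$ and $0<r\leq1$.
\end{lemma}

\begin{proof}
Let $N$ be large. By Vitali's covering lemma, the points $x\in E\cap B_0$ with $\mu(B(x,r))>Nr^n$ for some $r\leq 1$ form a set of $\sigma$-measure $\lesssim1/N$. By hypothesis, its $\mu$-measure is at most $\mu(B_0)/4$. The points with $\mu(B(x,r))<r^n/N$ for some $r\leq1$ can be covered by balls $B_i$ of this type with the $\frac15B_i$ disjoint. They form a set of $\mu$-measure at most $N^{-1}\sum_ir(B_i)^n\lesssim1/N$. Take for $F_0$ a large compact subset of what remains.
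\end{proof}

In particular $\mu|_{F_0}\lesssim\sigma$. Write $d(y)=\dist(y,F_0)$. From \eqref{eqmeas} and $u\leq1$ we get
\begin{equation}\label{eqgrowth}
u\lesssim d\ \text{ in $\R^{n+1}$},\qquad\sup_{B(x,r)}u\gtrsim r\ \text{ for $x\in F_0$ and $r\leq1/4$.}
\end{equation}
Since $u$ is a subsolution outside $K$, \eqref{eqholder} and \eqref{eqgrowth} show that, for $0<r\leq1$,
\begin{equation}\label{eqfar}
d(y)\leq Tr\ \text{ and }\ u(y)\geq r/T\quad\Longrightarrow\quad\delta(y)\gtrsim_Tr.
\end{equation}
Next, let $x\in F_0$ and $r\leq1/4$. Start at a point of $B(x,r)$ where $u\gtrsim r$, and move along the segment towards $x$ until $u$ has halved. The mean value theorem gives a constant $a\approx1$ and a point
\begin{equation}\label{eqpoint}
y\in B(x,r)\quad\text{with}\quad u(y)\geq ar\ \text{ and }\ |\nabla u(y)|\geq2a.
\end{equation}

The goal of this section is the following.

\begin{lemma}\label{lemrect}
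The set $F_0$ is contained in a uniformly $n$-rectifiable set $\Sigma$.
\end{lemma}

\subsection{The set $\Sigma$}

By Vitali's lemma, there are disjoint balls $B_j=B(y_j,t_j)$, with $y_j\in E\cap B(x_0,2)\setminus F_0$ and $t_j=d(y_j)/100$, such that the balls $5B_j$ cover $E\cap B(x_0,2)\setminus F_0$. Let $S_j$ be the sphere $\partial(\frac12B_j)$, and set
$$\Sigma=F_0\cup\bigcup_jS_j.$$
This set is compact, and $\HH^n(S_j)\approx\sigma(B_j)\approx\sigma(5B_j)$.

Let $x\in F_0$ and $r\leq1$. If $S_j$ meets $B(x,r)$ then $B_j\subset B(x,2r)$, and if $5B_j$ meets $B(x,r/2)$ then $S_j\subset B(x,r)$. Hence $\HH^n(\Sigma\cap B(x,r))\approx r^n$. The same estimate follows for $x\in S_j$, because $\Sigma\cap B_j=S_j$ and $d(x)\approx t_j$. Thus $\Sigma$ is $n$-AD-regular, with $\diam\Sigma\approx1$.

\subsection{Approximation by half-spaces}

Set $v=(|\nabla u|^2-a^2)_+^4$.

\begin{lemma}\label{lemcarl}
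For $0<\kappa<1/4$, $x\in F_0$ and $r\leq1/8$,
$$\int_{B(x,r)\cap\{\delta\geq\kappa d\}}u\,|\nabla v|^2\,dy\lesssim_\kappa r^n.$$
\end{lemma}

\begin{proof}
Constants may depend on $\kappa$. Where $\nabla u\neq0$, let
$$\mathcal A=|\nabla u|^{p-2}I+(p-2)|\nabla u|^{p-4}\,\nabla u\otimes\nabla u,\qquad\mathcal L=\dv(\mathcal A\nabla\,\cdot\,).$$
Then $\mathcal Lu=0$ and $\mathcal L\partial_iu=0$, so that
\begin{equation}\label{eqboch}
\mathcal L|\nabla u|^2=2\sum_i\mathcal A\nabla\partial_iu\cdot\nabla\partial_iu.
\end{equation}
Let $\chi$ be a Lipschitz function with values in $[0,1]$, equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$. For $0<t<r$ put
$$\zeta(y)=\chi\Bigl(\frac{\delta(y)}{\kappa d(y)}\Bigr)\,\chi\Bigl(\frac{\delta(y)}t\Bigr)\,\chi\Bigl(2-\frac{|y-x|}r\Bigr).$$
On the support of $\zeta$ we have $u\lesssim\delta$, and hence $|\nabla u|\lesssim1$. So $\mathcal A$ is bounded and uniformly elliptic where $\zeta v\neq0$. By \eqref{eqboch} and convexity, on the support of $\zeta$,
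$$\mathcal Lv\gtrsim(|\nabla u|^2-a^2)_+^3\,|\nabla^2u|^2\gtrsim|\nabla v|^2.$$
Integrating by parts, and testing $\mathcal Lu=0$ with $\zeta^2v$, we get
$$\int\zeta^2u\,\mathcal Lv=2\int\zeta v\,\mathcal A\nabla u\cdot\nabla\zeta-2\int\zeta u\,\mathcal A\nabla v\cdot\nabla\zeta.$$
By the Cauchy--Schwarz inequality,
$$\int\zeta^2u\,|\nabla v|^2\lesssim\int\bigl(|\nabla\zeta|+u|\nabla\zeta|^2\bigr)\lesssim\int|\nabla\zeta|.$$

The derivatives of the last two factors of $\zeta$ contribute $\lesssim r^n$, by AD-regularity. The derivative of the first factor is $\lesssim1/\delta$, and it is supported where $\kappa d/2\leq\delta\leq\kappa d$. Consider a Whitney cube of $\R^{n+1}\setminus E$, of side $s$, which meets this region within $B(x,2r)$. It contributes $\lesssim s^n$. Within distance $\lesssim s$ of it there is a surface ball of radius $\approx s$ on which $d\approx s$. These surface balls have bounded overlap and lie in $B(x,Cr)$, so the total is $\lesssim r^n$. Now let $t\to0$.
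\end{proof}

\begin{lemma}\label{lemhalf}
For each $\ve\in(0,1)$ there is $\kappa\in(0,1/100)$ with the following property. Let $x\in F_0$ and $r\leq\kappa^2$, and suppose that
\begin{itemize}
\item[(i)] $d\leq\kappa r$ on $E\cap B(x,r/\kappa)$, and
\item[(ii)] $\int_{B(x,r/\kappa)\cap\{\delta\geq\kappa r\}}u\,|\nabla v|^2\leq\kappa r^n$.
\end{itemize}
Then there is a half-space $H$ with $\dist(x,\partial H)\leq2r$ such that, within $B(x,r/\ve)$, the set $H$ does not meet $\Sigma$ and each point of $\partial H$ is at distance at most $\ve r$ from $\Sigma$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $\kappa\to0$ and the same structural constants. Rescale each of them by replacing $u$ with $u(x+r\,\cdot)/r$. By \eqref{eqgrowth}, \eqref{eqholder} and the gradient estimate, a subsequence converges locally uniformly in $\R^{n+1}$ to a function $u_\infty\geq0$. The convergence is also in $C^1_{loc}(\{u_\infty>0\})$, where $u_\infty$ is $p$-harmonic. We may assume that the rescaled boundaries converge to a closed set $Z\ni0$, locally in the Hausdorff sense. Then $u_\infty=0$ on $Z$. By (i), the rescaled sets $F_0$ and $\Sigma$ also converge to $Z$.

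By \eqref{eqpoint} there is a point $y$ with $|y|\leq1$, $u_\infty(y)\geq a$ and $|\nabla u_\infty(y)|\geq2a$. Let $U$ be the component of $\{u_\infty>0\}$ that contains it. By (ii), the function $(|\nabla u_\infty|^2-a^2)_+^4$ is constant in $U$. So $|\nabla u_\infty|$ is a positive constant in $U$, and \eqref{eqboch} shows that $u_\infty$ is affine there. As $u_\infty$ vanishes on $\partial U$, the set $U$ is a half-space. It contains $y$ and misses $Z$, whence $\dist(0,\partial U)\leq1$.

Also $\partial U\subset Z$. Indeed, $u_\infty$ is $p$-harmonic near each point outside $Z$, and by Harnack's inequality such a point cannot lie on $\partial U$. Translating $U$ into itself by $\ve/2$, we obtain a half-space with the required properties for all late terms of the sequence. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemrect}]
We check the hypothesis of Theorem \ref{teowhsa}. Fix a small $\ve>0$, and let $Q\in\DD(\Sigma)$.

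Suppose first that $\dist(Q,F_0)>\ell(Q)$, so that $z_Q\in S_j$ for some $j$. If $\ell(Q)\leq\ve^6t_j$, the exterior half-space tangent to $S_j$ at $z_Q$ shows that $Q$ is $\ve$-good. If not, then $d\approx_\ve\ell(Q)$ on $Q$. The cubes with this property have bounded overlap, so they form a Carleson family.

Suppose now that some $x\in F_0$ has $\dist(x,Q)\leq\ell(Q)$. Let $\kappa$ be given by Lemma \ref{lemhalf} for $\ve^3$, and put $r=\ell(Q)$. The cubes with $r>\kappa^2$ occupy boundedly many generations. Any other cube is $\ve$-good unless (i) or (ii) fails. If (i) fails, then
$$\sigma\bigl(\{y\in B(x,2r/\kappa):\kappa r/2\leq d(y)\leq2r/\kappa\}\bigr)\gtrsim_\kappa r^n.$$
These sets have bounded overlap as $Q$ varies, so such cubes form a Carleson family. The domains of integration in (ii) also have bounded overlap, and they lie in $\{\delta\geq\kappa^2d\}$. By Lemma \ref{lemcarl}, the cubes for which (ii) fails form a Carleson family too.
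\end{proof}

\section{The corona decomposition and the two sides of a tree}\label{seccorona}

This section is purely geometric, and is used for both Main Lemmas. Assume $\diam E>1$. Let $\Sigma$ be uniformly $n$-rectifiable, and let $F\subset E\cap\Sigma$ be compact, with $\diam F\approx1$. Fix $0<\eta\leq1/100$. Fix also a power of two $\ell_0\approx1$, with $\ell_0\leq1/1000$, which is the side length of some generation of $\DD(\Sigma)$.

\subsection{The corona decomposition}

Let $\DD$ be the family of cubes $Q\in\DD(\Sigma)$ which meet $F$ and have $\ell(Q)\leq\ell_0$. Choose $x_Q\in Q\cap F$ for each of them. Apply Theorem \ref{teocorona} with $\eta'$ a small absolute multiple of $\eta$. Call $Q\in\DD$ {\it bad} if it belongs to the family removed in that theorem, or if some $y\in E\cap B(x_Q,1000\,\ell(Q))$ has $\dist(y,F)>\eta'\ell(Q)$.

Let $\ttt\subset\DD$ consist of the cubes of side $\ell_0$, the bad cubes, their children, and the largest cubes of the families $\mathcal S$. For $R\in\ttt$, let $\tree(R)$ be the family of those $Q\in\DD$ for which $R$ is the smallest cube of $\ttt$ containing $Q$. We call $R\in\ttt$ {\it flat} if it is not bad. If $R$ is bad, then $\tree(R)=\{R\}$. Define
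$$d_R(y)=\inf_{Q\in\tree(R)}\bigl(\ell(Q)+\dist(y,Q)\bigr).$$
This function is $1$-Lipschitz, and $\dist(y,F)\leq d_R(y)$.

If $R$ is flat, then $\tree(R)$ contains no bad cube and lies in a single family $\mathcal S$. When working with $R$, we use coordinates $y=(y',y_{n+1})$ in which the associated graph is $y_{n+1}=\psi(y')$. We write $h(y)=y_{n+1}-\psi(y')$ for the height above it.

\begin{lemma}\label{lemcorona}
We have $\sum_{R\in\ttt}\ell(R)^n\lesssim_\eta1$. Moreover, if $R$ is flat, then
\begin{equation}\label{eqflat}
|h(y)|\leq\eta\,d_R(y)\qquad\text{for all $y\in E\cap B(x_R,1000\,\ell(R))$.}
\end{equation}
\end{lemma}

\begin{proof}
Near each bad cube $Q$ of the second kind there is a surface ball of $E$, of radius $\approx_\eta\ell(Q)$, on which $\dist(\cdot,F)\approx_\eta\ell(Q)$. These balls have bounded overlap and lie within distance $\lesssim1$ of $F$. Together with Theorem \ref{teocorona}, this gives the packing estimate.

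If $Q\in\tree(R)$, then $|h|\leq C\eta'\ell(Q)$ on $E\cap B(x_Q,1000\,\ell(Q))$, with $C$ absolute. When $d_R(y)\geq\ell(R)/4$, we use this with $Q=R$. Otherwise, for any $t\in(d_R(y),\ell(R)/4)$, take a cube of the tree with $\ell(Q)+\dist(y,Q)<t$, and use its ancestor with side length in $[t,2t)$. This gives $|h(y)|\leq2C\eta't$, and \eqref{eqflat} follows.
\end{proof}

\subsection{The two sides}

Let $R$ be flat and put $B_R=\overline B(x_R,2\ell(R))$. The {\it sides} of the tree are the sets
$$D^\pm=\{y:\pm h(y)>d_R(y)/10\}.$$
They are the regions above and below two graphs with Lipschitz constant at most $1/4$. By comparing with the points $x_Q$, we see that $|h|\leq2d_R$ everywhere. We also have
\begin{equation}\label{eqside}
\delta(y)\geq|h(y)|/2\qquad\text{for $y\in\overline{D^\pm}\cap B(x_R,500\,\ell(R))$.}
\end{equation}
Indeed, \eqref{eqflat} at a point of $E$ nearest to $y$ gives $|h(y)|\leq\eta d_R(y)+(1+2\eta)\delta(y)$, while $d_R(y)\leq10|h(y)|$.

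For $s>0$ with $s\geq d_R(z)$, let $z^\pm(s)$ be the point of height $\pm s$ on the vertical line through $z$. It is within distance $3s$ of $z$, and so it belongs to $D^\pm$.

\begin{lemma}\label{lemside}
Let $z\in B_R$ and $0<s\leq4\ell(R)$, with $d_R(z)\leq s$. Let $y\in\overline{D^\pm}\cap10B_R$ satisfy $|y-z|\leq Ts$ and $\delta(y)\geq s/T$. Then $y\sim_sz^\pm(s)$, with a constant depending only on $T$.
\end{lemma}

\begin{proof}
Take the sign $+$, and let $t=2(s+|y-z|)$, so that $h(y)\leq t$. Move $y$ vertically up to height $t$. Then move along $\{h=t\}$ over the segment $[y',z']$, and finally move down to $z^+(s)$. This curve stays within distance $3t$ of $z$. So $d_R\leq4t$ on it, and it lies in $\overline{D^+}\cap B(x_R,500\,\ell(R))$. By \eqref{eqside}, $\delta\geq\delta(y)/3$ on the first piece and $\delta\geq s/2$ on the other two.
\end{proof}

In particular, if $x\in R\cap F$, then for each sign the points $x^\pm(s)$, with $d_R(x)\leq s\leq\ell(R)$, form a chain towards $x$.

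\section{Flow lines and the Key Lemma}\label{secflow}

We return to Main Lemma \ref{lemA}. We use Section \ref{seccorona} with $F=F_0$, the set $\Sigma$ from Lemma \ref{lemrect}, and $\eta=1/100$.

\subsection{The flow lines}

Apply Theorem \ref{teosm} to $V=-|\nabla u|^{p-2}\nabla u\,dy$. By \eqref{eqdiv}, the curves start on $\partial K$, and their final points are distributed according to $\mu$. Also, for Borel sets $A$,
\begin{equation}\label{eqlength}
\int\HH^1(\gamma\cap A)\,d\pi(\gamma)\leq\int_A|\nabla u|^{p-1}dy.
\end{equation}
Since the decomposition has no cancellation, $\pi$-almost every curve has tangent $-\nabla u/|\nabla u|$ at $\HH^1$-almost every point. The function $u$ is continuous, and it is $C^1$ where $0<u<1$. Hence {\it $u$ is non-increasing along $\pi$-almost every curve}. We discard the other curves.

Let $\tau\in(0,1)$ be a small parameter, and put $\kappa=\tau^{1/(2p')}$. We say that $\gamma$ {\it lingers} in a ball $B$ of radius $r$ if
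$$\HH^1\bigl(\gamma\cap B\cap\{u\leq\tau r\}\bigr)\geq\kappa r.$$

\begin{lemma}\label{lemlinger}
Let $B$ be a ball of radius $r$ whose closure meets $F_0$. Then
$$\int\HH^1(\gamma\cap B)\,d\pi(\gamma)\lesssim r^{n+1}\quad\text{and}\quad\pi(\{\gamma:\text{$\gamma$ lingers in $B$}\})\lesssim\kappa r^n.$$
\end{lemma}

\begin{proof}
We have $\int_{2B}|\nabla u|^p\lesssim r^{n+1}$ and $\nu(2B)\lesssim r^n$. If $4B$ misses $K$, this follows from Caccioppoli's inequality and \eqref{eqgrowth}. Otherwise $r\gtrsim1$, and it follows from the global bounds. H\"older's inequality and \eqref{eqlength} now give the first assertion.

Take a cutoff $\varphi$ with $\chi_B\leq\varphi\leq\chi_{2B}$ and $|\nabla\varphi|\lesssim1/r$. Testing \eqref{eqdiv} with $\varphi\min(u,\tau r)\in W_0^{1,p}(G)$, we obtain
$$\int_{B\cap\{u\leq\tau r\}}|\nabla u|^p\leq\tau r\,\nu(2B)+\tau r\int|\nabla u|^{p-1}|\nabla\varphi|\lesssim\tau r^{n+1}.$$
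So the integral of $|\nabla u|^{p-1}$ over the same set is $\lesssim\tau^{1/p'}r^{n+1}=\kappa^2r^{n+1}$. The second assertion follows from \eqref{eqlength} and Chebyshev's inequality.
\end{proof}

\subsection{Stopping where the two sides are linked}

The next construction is our version of the stopping condition by well separated big corkscrews in \cite{AMT}. Let $\Gamma>1$ be a large parameter, and let $R$ be flat. A pair $(z,s)$ is {\it linked} if $z\in B_R$, $0<s\leq4\ell(R)$, $d_R(z)\leq s$, and $z^+(s)\sim_sz^-(s)$ with constant $\Gamma$. Define
$$g_R(y)=\sup\bigl\{(s-|y-z|)_+:\text{$(z,s)$ is linked}\bigr\},$$
with $\sup\varnothing=0$. Let $\rho$ be either of the two functions
$$d_R,\qquad\max(d_R,g_R).$$
Whatever the value of $\Gamma$, the function $\rho$ is $1$-Lipschitz, and $d\leq\rho\leq4\ell(R)$ on $B_R$. Consider the slab
$$S(R,\rho)=\{y\in B_R:\rho(y)>0,\ |h(y)|\leq\rho(y)/10\}.$$

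By Vitali's lemma, there is a family $\mathcal B(R,\rho)$ of balls $B=B(z,\rho(z))$, centered in this slab, such that the balls $\frac1{10}B$ are disjoint and the balls $\frac12B$ cover the slab. On $\frac12B$ we have $\frac12r(B)\leq\rho\leq\frac32r(B)$, so the balls $\frac12B$ have bounded overlap. Each of them contains a piece of the graph $\{h=0\}$ of measure $\gtrsim r(B)^n$. Therefore $\sum_{B\in\mathcal B(R,\rho)}r(B)^n\lesssim\ell(R)^n$.

Let $\mathcal B$ consist of the balls of all the families $\mathcal B(R,\rho)$, the balls $B(x_R,4\ell(R))$ with $R\in\ttt$, and the ball $B(x_0,20)$. The closure of each of them meets $F_0$. By Lemma \ref{lemcorona},
\begin{equation}\label{eqpack}
\sum_{B\in\mathcal B}r(B)^n\lesssim1,\qquad\text{with a constant independent of $\Gamma$.}
\end{equation}

\subsection{The Key Lemma}

Given $L>1$, we call a curve $\gamma$ {\it good} if it ends in $F_0$, lingers in no ball of $\mathcal B$, and satisfies
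\begin{equation}\label{eqslab}
\int_{\gamma\cap S(R,\rho)}\frac{d\HH^1}\rho\leq L\qquad\text{for every flat $R$ and both choices of $\rho$.}
\end{equation}
By Lemma \ref{lemlinger} and \eqref{eqpack}, the sum over $R$ and $\rho$ of the integrals in \eqref{eqslab} has $\pi$-integral $\lesssim1$. By the same two results, the curves which linger in some ball of $\mathcal B$ have $\pi$-measure $\lesssim\kappa$. We may therefore fix $L$ large and then $\tau$ small so that, {\it for every $\Gamma$},
\begin{equation}\label{eqgood}
\pi(\{\gamma:\text{$\gamma$ is good}\})\geq\mu(F_0)/2.
\end{equation}
We take $\tau$ so small that also $20\kappa\leq\ell_0$ and $\log\frac1{12\kappa}>L$.

\begin{lemma}[Key Lemma]\label{keylemma}
If $\Gamma$ is large enough, depending on $L$ and $\tau$, then there is a $\lambda$-carrot curve from $X$ to the final point of every good curve. Here $\lambda>0$ depends only on $L,\tau,\Gamma$ and $n,p,C_0,\ve_0$.
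\end{lemma}

\begin{proof}[Proof of Main Lemma \ref{lemA}]
Let $F_X$ be the set of points of $F_0$ that can be reached from $X$ by a $\lambda$-carrot curve. It is compact, by the Arzel\`a--Ascoli theorem, and it lies in $\Sigma$. By the Key Lemma and \eqref{eqgood}, $\sigma(F_X)\gtrsim\mu(F_X)\geq\mu(F_0)/2\approx1$.
\end{proof}

\section{Proof of the Key Lemma}

In this section constants may depend on $L$ and $\tau$. They depend on $\Gamma$ only where we say so.

Let $\gamma$ be a good curve with final point $x$. For $0<r\leq\ell_0$, let $\gamma_r$ be the last point of $\gamma$ at distance $r$ from $x$. The part of $\gamma$ after $\gamma_r$ lies in $\overline B(x,r)$ and has length at least $r$. Since $u$ is non-increasing along $\gamma$, and $\gamma$ does not linger in $B(x_R,4\ell(R))$, we have
\begin{equation}\label{eqsteep}
u>\tau\ell(R)\ \text{ on $\gamma$ up to the point $\gamma_{4\kappa\ell(R)}$,}\qquad\text{whenever $x\in R\in\ttt$.}
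\end{equation}
In the same way, using $B(x_0,20)$, we find that $u>\tau$ on $\gamma$ up to $\gamma_{\ell_0}$. As $\gamma$ starts on $\partial K$, \eqref{eqfar} gives $X\sim_1\gamma_{\ell_0}$.

Let $R\in\ttt$ contain $x$, and put $\ell=\ell(R)$. Let $b$ be the side length of the next smaller cube of $\ttt$ containing $x$, or $b=0$ if there is none. By Lemma \ref{lemchain}, it suffices to construct, with uniform constants, a chain towards $x$ from scale $\ell$ to scale $b$ which starts at $\gamma_\ell$ and, if $b>0$, ends at $\gamma_b$.

If $b\geq4\kappa\ell$, the curve $\gamma$ itself provides such a chain, by \eqref{eqsteep} and \eqref{eqfar}. So assume that $b<4\kappa\ell$. Then $R$ is flat and $d_R(x)\leq2b$. Choose
$$\rho=\begin{cases}\max(d_R,g_R)&\text{if $g_R(x)\leq2b$,}\\ d_R&\text{if $g_R(x)>2b$,}\end{cases}$$
and write $S=S(R,\rho)$. In both cases
\begin{equation}\label{eqrho}
\rho(y)\leq|y-x|+2b.
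\end{equation}
After $\gamma_\ell$ the curve stays in $B_R$. Also, $\rho>0$ wherever $u>0$, by \eqref{eqgrowth}. Since $\rho$ is $1$-Lipschitz, \eqref{eqslab} shows that $\log\rho$ oscillates by at most $L$ on any subarc $I\subset S$ of $\gamma$. Consequently,
\begin{equation}\label{eqshort}
\HH^1(I)\leq Le^L\rho(z)\qquad\text{for every subarc $I\subset S$ and every $z\in I$.}
\end{equation}

\medskip
\noindent{\bf 1. Entering a side.}
By \eqref{eqrho}, the integral of $1/\rho$ over the arc from $\gamma_\ell$ to $\gamma_{4\kappa\ell}$ is at least
$$\int_{4\kappa\ell}^\ell\frac{dt}{t+8\kappa\ell}\geq\log\frac1{12\kappa}>L.$$
So this arc contains a point $y_1\notin S$, and then $y_1\in D^i$ for some sign $i$. By \eqref{eqsteep} and \eqref{eqfar}, $\delta\gtrsim\ell$ on the arc. Lemma \ref{lemside} gives
$$\gamma_\ell\sim_\ell y_1\sim_\ell x^i(\ell).$$
If $b=0$, the points $x^i(s)$, $0<s\leq\ell$, complete the chain. From now on $b>0$.

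\medskip
\noindent{\bf 2. Leaving a side.}
Let $y_2$ be the last point of the arc from $y_1$ to $\gamma_b$ at which $|h|\geq\rho/10$, and let $j$ be the sign of $h(y_2)$. The arc from $y_2$ to $\gamma_b$ is a single point or lies in $S$. By \eqref{eqshort} and \eqref{eqrho}, its length is $\lesssim b$. On it $u>\tau b$, by \eqref{eqsteep} for the next cube of $\ttt$, and so $\delta\gtrsim b$. Lemma \ref{lemside} gives
$$\gamma_b\sim_by_2\sim_bx^j(2b).$$
If $i=j$, the points $x^i(s)$, $2b\leq s\leq\ell$, complete the chain.

\medskip
\noindent{\bf 3. The case $i\neq j$ and $g_R(x)>2b$.}
There is a linked pair $(z,s)$ with $|z-x|+2b<s\leq4\ell$. By Lemma \ref{lemside},
$$x^+(s)\sim_sz^+(s)\sim_sz^-(s)\sim_sx^-(s).$$
So we can descend on the side $i$ to a scale comparable to $s$, cross over, and continue on the side $j$ down to scale $2b$. The constant of this chain depends on $\Gamma$.

\medskip
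\noindent{\bf 4. The case $i\neq j$ and $g_R(x)\leq2b$.}
We show that this case does not occur. Here $\rho\geq g_R$. Between $y_1$ and $y_2$ there is a subarc $I\subset S$ such that $h/\rho$ equals $1/10$ at one endpoint and $-1/10$ at the other. Let $z$ be its final point, and set $s=2\rho(z)$. By \eqref{eqrho}, $s\leq4\ell$.

Take $B\in\mathcal B(R,\rho)$ with $z\in\frac12B$. After $z$, the curve passes through $\gamma_b$ and $x$. By \eqref{eqrho}, this part of the curve has diameter at least
$$\max(|z-x|,b)\geq\rho(z)/3\geq r(B)/6.$$
So it has length at least $r(B)/6$ inside $B$. Since $\gamma$ does not linger in $B$, we must have $u(z)>\tau r(B)\geq\tau s/3$. By monotonicity, $u>\tau s/3$ on all of $I$.

By \eqref{eqshort} and \eqref{eqfar}, the arc $I$ has length $\lesssim s$, and $\delta\gtrsim s$ on it. Its endpoints lie in $\overline{D^+}$ and $\overline{D^-}$. By Lemma \ref{lemside}, $z^+(s)\sim_sz^-(s)$ with a constant that does not depend on $\Gamma$. We fix $\Gamma$ larger than this constant. Then $(z,s)$ is linked, and
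$$\rho(z)\geq g_R(z)\geq s=2\rho(z)>0,$$
which is absurd. This proves the Key Lemma. \qed

\section{Proof of Main Lemma \ref{lemB}}

We use Section \ref{seccorona} with $F=F_X$ and $\eta=\lambda/100$, and we may assume that $u(X)=1$. All the curves and balls below lie in $B(X,2/\lambda)$. For a flat cube $R$ and $Q\in\tree(R)$, we write $Q^\pm=x_Q^\pm(\ell(Q))$.

\subsection{Two auxiliary lemmas}

\begin{lemma}\label{lemopen}
Let $R$ be flat and $Q\in\tree(R)$. Suppose that
\begin{equation}\label{eqopen}
|y-x_Q|\leq2\ell(Q)\quad\text{and}\quad\delta(y)\geq\lambda\ell(Q)/2.
\end{equation}
If $\pm h(y)\geq0$, then $u(y)\approx u(Q^\pm)$.
\end{lemma}

\begin{proof}
Take the sign $+$ and write $\ell=\ell(Q)$. By \eqref{eqflat}, $|h|\leq\lambda\ell/20$ on $E\cap B(x_Q,4\ell)$. It follows that $\delta(y+te)\geq\lambda\ell/10$ for $0\leq t\leq\ell$. Indeed, use \eqref{eqopen} when $t\leq\lambda\ell/4$, and compare heights otherwise. As $y+\ell e\in D^+$, Lemma \ref{lemside} gives $y\sim_\ell Q^+$. Now apply Harnack's inequality.
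\end{proof}

We call $Q$ {\it open} if \eqref{eqopen} holds for some $y$ with $h(y)=0$. In that case $u(Q^+)\approx u(Q^-)$.

Given $\beta\in(0,1)$ and $Q\in\tree(R)$, let $\low^\pm(Q)$ be the family of cubes $P\in\tree(R)$, $P\subset Q$, such that
$$\frac{u(P^\pm)}{\ell(P)}<\beta\,\frac{u(Q^\pm)}{\ell(Q)}.$$

\begin{lemma}\label{lemlow}
For some $c>0$, we have $\sigma\bigl(F\cap\bigcup_{P\in\low^\pm(Q)}P\bigr)\lesssim\beta^c\,\ell(Q)^n$.
\end{lemma}

\begin{proof}
Take the sign $+$. We may assume that $u(Q^+)>0$, and in this proof we rescale so that $\ell(Q)=u(Q^+)=1$. By \eqref{eqside}, $u$ is $p$-harmonic in $D^+\cap B(x_Q,200)$. Let $v$ be the $p$-capacitary potential, in this set, of the closed unit ball centered at $x_Q^+(100)$. By Harnack's inequality and the comparison principle, $v\lesssim u$ and $v(Q^+)\approx1$.

For $P\in\tree(R)$, $P\subset Q$, let $w_P$ be the point of $\partial D^+$ on the vertical line through $x_P$. Since $h(w_P)=d_R(w_P)/10$, we have $0\leq h(w_P)\leq\ell(P)/8$. Put $\Delta_P=\partial D^+\cap B(w_P,\ell(P))$. Then $\Delta_P\subset B(x_P,2\ell(P))\cap B(w_Q,4)$. By Theorem \ref{teoln} and Harnack's inequality,
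$$\mu_v(\Delta_P)\approx\ell(P)^n\bigl(v(P^+)/\ell(P)\bigr)^{p-1},\qquad\mu_v(B(w_Q,4))\approx1.$$
Choose cubes $P_k\in\low^+(Q)$ such that the balls $B(x_{P_k},2\ell(P_k))$ are disjoint and their fivefold dilates cover all the cubes of $\low^+(Q)$. Then
$$\mu_v\Bigl(\bigcup_k\Delta_{P_k}\Bigr)\lesssim\beta^{p-1}\sum_k\ell(P_k)^n\lesssim\beta^{p-1}.$$
The $A_\infty$ property in Theorem \ref{teoln} now gives $\sum_k\ell(P_k)^n\lesssim\beta^c$.
\end{proof}

\subsection{Propagation of the lower bound}

Remove from $F$ the points which belong to more than $N$ cubes of $\ttt$. For each flat $R$, remove also the cubes of $\low^+(Q)\cup\low^-(Q)$, where $Q$ is either $R$ or a maximal open cube of $\tree(R)$. The maximal open cubes of a tree are disjoint. So, by Lemmas \ref{lemcorona} and \ref{lemlow}, we have removed a set of $\sigma$-measure $\lesssim N^{-1}+\beta^c$. Fix $N$ and $\beta$ so that the remaining set $F'$ has $\sigma(F')\geq\theta/2$.

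Let $x\in F'$, and let $\gamma$ be a $\lambda$-carrot curve from $X$ to $x$, parametrized by arc length from $x$. Let $R_1\supset\dots\supset R_m$, $m\leq N$, be the cubes of $\ttt$ which contain $x$. Write
$$\ell_k=\ell(R_k),\qquad a_k=u(\gamma(\ell_k))/\ell_k.$$
Harnack's inequality along $\gamma$ gives $a_1\gtrsim1$. We claim that $a_{k+1}\gtrsim\beta^2a_k$ for $k<m$. If $R_k$ is bad, then $\ell_{k+1}=\ell_k/2$, and the claim is again Harnack's inequality.

Let $R_k$ be flat, and let $i$ be a sign such that $i\,h(\gamma(\ell_k))\geq0$. By Lemma \ref{lemopen} and the definition of $F'$,
\begin{equation}\label{eqprop}
u(P^i)\gtrsim\beta a_k\,\ell(P)\qquad\text{whenever $x\in P\in\tree(R_k)$.}
\end{equation}
For $k<m$, let $P$ be the parent of $R_{k+1}$. The point $\gamma(\ell_{k+1})$ satisfies \eqref{eqopen} for $P$. If $i\,h(\gamma(\ell_{k+1}))\geq0$, the claim follows from \eqref{eqprop} and Lemma \ref{lemopen}. Otherwise $h(\gamma(t))=0$ for some $t\in(\ell_{k+1},\ell_k]$. The cube of $\tree(R_k)$ which contains $x$ and has side length in $[t,2t)$ is then open. So $P$ lies in a maximal open cube $Q$, and
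$$a_{k+1}\approx\frac{u(P^{-i})}{\ell(P)}\geq\beta\,\frac{u(Q^{-i})}{\ell(Q)}\approx\beta\,\frac{u(Q^i)}{\ell(Q)}\gtrsim\beta^2a_k.$$
This proves the claim, and hence $a_m\geq(c\beta^2)^N$.

Finally, $\tree(R_m)$ contains all the smaller cubes which contain $x$. So $R_m$ is flat, and \eqref{eqprop} for $k=m$ gives the conclusion of Main Lemma \ref{lemB}. \qed

\section{The reverse H\"older inequality}\label{secrh}

It remains to prove that (b) implies (c) in Theorem \ref{teo1}. Assume (b), and put $C_1=100/\lambda$. We write $\mu=\mu_u$, and we let $k$ be the density of the part of $\mu$ which is absolutely continuous with respect to $\sigma$.

\begin{lemma}\label{lemdoub}
Let $B$ be a ball centered on $E$ with radius $r<\diam E/C_1$, and let $u\in\PP(C_1B)$. If $0<\mu(C_1B)\leq N\mu(B)$, then for some $c=c(N)>0$,
$$\sigma\bigl(\{y\in C_1B:k(y)\geq c\,\mu(B)/r^n\}\bigr)\geq c\,r^n.$$
\end{lemma}

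\begin{proof}
By \eqref{eqmeas} there is $X\in2B$ such that
$$\Bigl(\frac{u(X)}r\Bigr)^{p-1}\gtrsim\frac{\mu(B)}{r^n}\gtrsim_N\Bigl(\frac1r\sup_{4B}u\Bigr)^{p-1}.$$
So $X\in\Omega$, and $\delta(X)\approx_Nr$ by \eqref{eqholder}. Apply Main Lemma \ref{lemB} at $X$, after rescaling, and use \eqref{eqmeas} again. We obtain a subset of $E\cap C_1B$ of measure $\gtrsim_Nr^n$, at each point $y$ of which
$$\liminf_{s\to0}\frac{\mu(B(y,s))}{s^n}\gtrsim\Bigl(\frac{u(X)}{\delta(X)}\Bigr)^{p-1}\gtrsim\frac{\mu(B)}{r^n}.$$
The lemma follows by differentiation of measures.
\end{proof}

Now let $B$ and $u\in\PP(4B)$ be as in (c). We may assume that $r(B)=1$ and $\mu(2B)=1$. Set
$$w(y)=\dist(y,\R^{n+1}\setminus2B),\qquad m=w^n\mu,\qquad f=w^nk,$$
and, for $x\in E\cap2B$,
$$M(x)=\sup_{0<r\leq w(x)/2}\frac{m(B(x,r))}{r^n}.$$
For radii $r\geq w(x)/(100C_1)$, the quotient in this supremum is at most a constant $t_0$.

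Suppose that $M(x)>t>t_0$. Among the radii $r\leq w(x)/2$ with $m(B(x,r))>tr^n$, choose one which exceeds half of their supremum. Then $r<w(x)/(100C_1)$ and $m(B(x,5C_1r))\leq t(5C_1r)^n$. Since $w\approx w(x)$ on the latter ball, Lemma \ref{lemdoub} applies to $B(x,r)$ with $N\lesssim1$. It gives
$$m(B(x,5C_1r))\lesssim tr^n\lesssim t\,\sigma\bigl(B(x,C_1r)\cap\{f>ct\}\bigr).$$
By Vitali's lemma,
\begin{equation}\label{eqlevel}
m(\{M>t\})\lesssim t\,\sigma(\{f>ct\})\qquad\text{for $t>t_0$.}
\end{equation}
As $\int f\,d\sigma\lesssim1$, the right-hand side tends to $0$ when $t\to\infty$. So $M<\infty$ holds $m$-almost everywhere. It follows that $m\ll\sigma$, that is, $m=f\sigma$.

Since $f\lesssim M$ almost everywhere, \eqref{eqlevel} yields
$$\int_{\{f>t\}}f\,d\sigma\lesssim t\,\sigma(\{f>c't\})$$
for all $t$ larger than some constant $t_1$. Multiply by $\ve t^{\ve-1}$, where $0<\ve<1$, and integrate over $[t_1,T]$. With $f_T=\min(f,T)$, we get
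$$\int f\,f_T^\ve\,d\sigma\leq t_1^\ve\int f\,d\sigma+C\ve\int f\,f_T^\ve\,d\sigma.$$
Fix $\ve$ with $C\ve\leq1/2$ and let $T\to\infty$. Then $\int f^{1+\ve}d\sigma\lesssim1$. Since $w\geq1$ on $B$, this is (c) with $q=1+\ve$. The proof of Theorem \ref{teo1} is complete. \qed

\end{document}
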